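# Tangent cones of complete Kähler manifolds with nonnegative bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a complete Kähler manifold with positive bisectional curvature and maximal volume growth can have a continuum of non-isometric tangent cones at infinity. We also prove that the tangent cone is unique whenever the monotone quantity in Ni's heat flow formula approaches its limit at a Dini rate. This rate is optimal. Applications to Gromov–Hausdorff limits and to the Kähler–Ricci flow are given.

## §0 Introduction

Let $(M^m,g)$, $m\ge2$, be a complete Kähler manifold with nonnegative holomorphic bisectional curvature and maximal volume growth, and let $o\in M$. A *tangent cone at infinity* is a pointed Gromov–Hausdorff limit of $(M,R_i^{-2}g,o)$ with $R_i\to\infty$. These cones are a main tool in Liu's uniformization of such manifolds [L2]. Does the cone depend on the sequence $R_i$?

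For nonnegative sectional curvature it does not, by Toponogov's theorem. For nonnegative Ricci curvature it can, by Perelman [P] and Colding–Naber [CN], and a Kähler example was found recently by Dai–Zhang [DZ]. For bisectional curvature, all the cones are biholomorphic to $\mathbb C^m$ [LT], [Lo], and they have the same holomorphic spectrum and the same integral of scalar curvature over the unit ball [L3]. Whether they are isometric has, to our knowledge, remained open. We show that they need not be, and we find a sharp condition under which they are.

Let $\omega_{FS}$ be the form on $\mathbb P^{m-1}$ induced by $\sqrt{-1}\partial\bar\partial\log|z|^2$. Fix $\beta\in(0,1)$. If $h\in C^\infty(\mathbb P^{m-1})$ and $\omega^T=\beta(\omega_{FS}+\sqrt{-1}\partial\bar\partial h)>0$, let $C(\beta,h)$ be $\mathbb C^m$ with the cone metric $\sqrt{-1}\partial\bar\partial(|z|^{2\beta}e^{\beta h})$. Call $h$ *admissible* if the curvature of $\omega^T$ satisfies
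$$R^T(X,\bar X,Y,\bar Y)>|X|^2|Y|^2+|\langle X,Y\rangle|^2\qquad\text{for }X,Y\neq0. \tag{0.1}$$
The admissible functions form an open set containing $0$. Let $\mathcal U_\beta$ be the connected component of $0$.

**Theorem 0.1.** *Let $\mathcal K\subset\mathcal U_\beta$ be nonempty, compact and connected in the $C^\infty$ topology. There is a complete Kähler metric on $\mathbb C^m$ with positive bisectional curvature, maximal volume growth and quadratic curvature decay whose tangent cones at infinity are exactly the cones $C(\beta,h)$, $h\in\mathcal K$. For suitable $\mathcal K$, these include a continuum of pairwise non-isometric cones.*

What governs this phenomenon is Ni's monotonicity formula [N1]. Let $H$ be the heat kernel of $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, let $\mathcal R=g^{i\bar j}R_{i\bar j}$, and put
$$w(t)=\int_M H(o,y,t)\,\mathcal R(y)\,dV(y).$$
Ni's formula says that $tw(t)$ is nondecreasing. Its limit $\nu$ is finite, and is the Lelong number of the Ricci form at infinity. In [N1] the values of such monotone quantities at $t=0$ and $t=\infty$ are compared in order to count holomorphic functions. We use instead the accumulated defect
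$$D(t)=\int_1^t\bigl(\nu-s\,w(s)\bigr)\frac{ds}{s}\ \ge 0. \tag{0.2}$$

**Theorem 0.2.** *Let $M$ be a complete Kähler manifold with nonnegative bisectional curvature and maximal volume growth. If $D(t)$ is bounded as $t\to\infty$, then the tangent cone at infinity is unique.*

No upper curvature bound is assumed here, and the link of the cone may be singular. No weaker bound on the growth of $D$ suffices.

**Theorem 0.3.** *Let $\Theta:[1,\infty)\to[0,\infty)$ be nondecreasing and unbounded. The metric in Theorem 0.1 can be chosen so that $D(t)\le\Theta(t)$ for all large $t$.*

There is a classical model for these results. The Bishop–Lelong formula gives a positive closed current in $\mathbb C^m$ a Lelong number, but Kiselman [K] showed that the current need not have a unique tangent cone. Blel–Demailly–Mouzali [BDM] proved uniqueness under a Dini condition on the mass ratio. In our setting the metric itself is rescaled, and the heat flow takes the place of the mass ratio.

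The idea behind Theorem 0.2 is that $D$ measures how the Jacobian of a system of polynomial growth coordinates degenerates under rescaling. If $D$ is bounded, all tangent cones can be seen in one chart. In that chart the dual metric is a plurisubharmonic function on $\mathbb C^{2m}$, and a convexity argument shows that it converges. The uniqueness theorems of Colding–Minicozzi [CM] and Donaldson–Sun [DS] rely instead on the Einstein equation.

The examples move slowly through a family of cones, as in [P] and [CN]. The difficulty is that the bisectional curvature of a cone vanishes whenever one of the two directions is radial. We show that these curvatures feel the motion only to second order.

In §1 we construct the chart, and in §2 we prove Theorem 0.2. In §3 we derive the curvature estimate, from which Theorems 0.1 and 0.3 are deduced in §4. Two applications are given in §5.

## §1 The monotonicity formula and a common chart

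We normalize so that $g_{i\bar j}=\delta_{ij}$ is the Euclidean metric. Its heat kernel is then $(\pi t)^{-m}e^{-|z|^2/t}$. In this section and the next, $M$ has nonnegative bisectional curvature and maximal volume growth, and $r$ is the distance to $o$.

We use the following results of Liu [L1], [L2], [L3], Lee–Tam [LT] and Lott [Lo]. They are collected in [L3, §2].

**Theorem 1.1.** *There are numbers $d_1,\dots,d_m\ge1$ with the following properties.*

*(i) There is a biholomorphism $z=(z_1,\dots,z_m):M\to\mathbb C^m$ with $z(o)=0$ and $|z_j|\le C(1+r)^{d_j}$.*

*(ii) Every tangent cone $V$ is a metric cone and a complex manifold, on which locally uniform limits of holomorphic functions are holomorphic. There is a biholomorphism $\zeta:V\to\mathbb C^m$ with $\zeta_j$ homogeneous of degree $d_j$. Near the vertex, $\zeta$ is a uniform limit of holomorphic charts $\zeta^{(i)}$ defined on balls of fixed radius in the rescaled manifolds.*

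*(iii) For a constant $c_m$ depending only on $m$,*
$$\lim_{r\to\infty}\frac{r^2}{\operatorname{Vol}B(o,r)}\int_{B(o,r)}\mathcal R=c_m\Bigl(\sum_j d_j-m\Bigr).$$

Testing (iii) on the product of $\mathbb C^{m-1}$ with a smoothed two-dimensional cone of angle $2\pi/d$ gives $c_m=m$.

Identify $M$ with $\mathbb C^m$ by (i), and set
$$u=\log|dz_1\wedge\dots\wedge dz_m|^2=-\log\det(g_{i\bar j}),\qquad v(t)=\int_M H(o,y,t)\,u(y)\,dV(y).$$
Then $u$ is plurisubharmonic and $\Delta u=\mathcal R$. The gradient estimate [CY] gives
$$|dz_j|\le C(1+r)^{d_j-1}. \tag{1.1}$$

**Lemma 1.1.** *We have $v'=w$, the function $tw(t)$ is nondecreasing, and $\nu=\sum_j d_j-m$.*

*Proof.* By (1.1), $dz_1\wedge\dots\wedge dz_m$ is a holomorphic section of polynomial growth of the nonpositive line bundle $K_M$. The first two assertions are Ni's formula for such a section [N1, Lemma 3.1 and the proof of Theorem 3.2]. The function $v$ is finite because $v(t)\ge u(o)$.

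Let $\theta$ be the asymptotic volume ratio and let $\nu_0=\sum d_j-m$. By (iii),
$$\int_{B(o,r)}\mathcal R=\Bigl(\frac{\theta\pi^m\nu_0}{(m-1)!}+o(1)\Bigr)r^{2m-2}.$$
By [LTW, Theorem 2.1], as $t\to\infty$,
$$H(o,y,t)=(1+o(1))\,\theta^{-1}(\pi t)^{-m}e^{-r^2/t},$$
uniformly for $r/\sqrt t$ in compact subsets of $(0,\infty)$. The Gaussian upper bound of [LY] controls the remaining regions. Hence
$$\lim_{t\to\infty}tw(t)=\frac{\nu_0}{(m-1)!}\int_0^\infty e^{-x}\,d(x^{m-1})=\nu_0.\qquad\square$$

For $\tau\in\mathbb C$ let $\Phi_\tau(z)=(e^{d_1\tau}z_1,\dots,e^{d_m\tau}z_m)$. For real $\tau\ge0$ put
$$g_\tau=e^{-2\tau}\Phi_\tau^*g,\qquad u_\tau=-\log\det g_\tau .$$
Thus $(\mathbb C^m,g_\tau,0)$ is isometric to $(M,e^{-2\tau}g,o)$. We write $\operatorname{dist}_\tau$, $r_\tau$, $H_\tau$ and $dV_\tau$ for the objects associated with $g_\tau$. By (i) and (1.1), uniformly in $\tau\ge 0$,
$$|z_j|\le C(1+r_\tau)^{d_j},\qquad |dz_j|_{g_\tau}\le C(1+r_\tau)^{d_j-1},\qquad u_\tau\le C\log(2+r_\tau). \tag{1.2}$$
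Lemma 1.1 gives $u_\tau=u\circ\Phi_\tau-2\nu\tau$. By the scaling of the heat kernel,
$$\int H_\tau(0,y,1)\,u_\tau(y)\,dV_\tau(y)=v(e^{2\tau})-2\nu\tau=v(1)-D(e^{2\tau}). \tag{1.3}$$

**Lemma 1.2.** *Suppose $D$ is bounded, and let $r_0>0$. There is no sequence $\tau_i\to\infty$ along which $\sup_{\{r_{\tau_i}\le r_0\}}u_{\tau_i}\to-\infty$.*

*Proof.* By the Gaussian bounds of [LY], the measure $H_\tau(0,\cdot,1)\,dV_\tau$ gives the ball $\{r_\tau\le r_0\}$ a mass bounded below independently of $\tau$. By (1.2), the integral of $u_\tau^+$ against this measure is bounded above. Along such a sequence the left side of (1.3) would therefore tend to $-\infty$, while the right side is bounded. $\square$

**Proposition 1.1.** *Suppose $D$ is bounded. Let $\tau_i\to\infty$ be a sequence along which $(\mathbb C^m,g_{\tau_i},0)$ converges to a tangent cone $V$. Along a subsequence, $\operatorname{dist}_{\tau_i}$ converges locally uniformly on $\mathbb C^m\times\mathbb C^m$ to a distance which makes $\mathbb C^m$ isometric to $V$.*

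*Proof.* By (1.2), along a subsequence the coordinate functions of $(\mathbb C^m,g_{\tau_i})$ converge to holomorphic functions $Z_j$ on $V$. Since (i) gives $|z_j|\le C(e^{-\tau}+r_\tau)^{d_j}$, we have $|Z_j|\le Cr_V^{d_j}$ on all of $V$.

By homogeneity, $r_V$ is comparable to $\sum_k|\zeta_k|^{1/d_k}$. Apply the Cauchy estimates on the polydiscs $\{|\zeta_k|\le R^{d_k}\}$, and let $R\to0$ and $R\to\infty$. This shows that $Z_j$ is a weighted homogeneous polynomial of degree $d_j$ in $\zeta$. The Jacobian $J=\det(\partial Z/\partial\zeta)$ then has weighted degree zero, so it is constant.

Near the base point,
$$u_{\tau_i}=\log\bigl|\det(\partial z/\partial\zeta^{(i)})\bigr|^2+\log\bigl|d\zeta^{(i)}_1\wedge\dots\wedge d\zeta^{(i)}_m\bigr|^2_{g_{\tau_i}}.$$
On a smaller ball of fixed radius, the determinant converges uniformly to $J$, and the last term is bounded above by the gradient estimate. Lemma 1.2 forces $J\ne0$. So $Z$ is biholomorphic near the vertex, and by homogeneity $Z:V\to\mathbb C^m$ is a biholomorphism.

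Let $U\subset\mathbb C^m$ be a Euclidean ball about $0$. Choose $R$ so that $Z(\{r_V=R\})$ does not meet $\overline U$. For large $i$, the sphere $\{r_{\tau_i}=R\}$ does not meet $U$ either. Since $U$ is connected, $U\subset\{r_{\tau_i}<R\}$. On these balls the coordinate maps converge uniformly to the homeomorphism $Z$. Hence
$$\operatorname{dist}_{\tau_i}(x,y)\to\operatorname{dist}_V(Z^{-1}x,Z^{-1}y)$$
uniformly on $U\times U$. $\square$

Every sequence $\tau_i\to\infty$ has a subsequence to which the proposition applies. So if $D$ is bounded, then
$$\sup_{\tau\ge0}\ \sup_K r_\tau<\infty\qquad\text{for every compact }K\subset\mathbb C^m. \tag{1.4}$$

## §2 Uniqueness of the tangent cone

Throughout this section $D$ is bounded. We first show that the dual metrics converge, and then that their limit determines the distance.

**Lemma 2.1.** *As $\tau\to\infty$, the matrices $(g_\tau^{i\bar j})$ converge in $L^1_{loc}(\mathbb C^m)$ to a matrix-valued function $A$.*

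*Proof.* Since the bisectional curvature is nonnegative, $T^*M$ is Griffiths seminegative. So $F(z,\xi)=g^{i\bar j}(z)\xi_i\bar\xi_j$ is plurisubharmonic on $T^*M=\mathbb C^{2m}$. Put
$$\Psi_\tau(z,\xi)=(\Phi_\tau z,\ e^{\tau}\Phi_{-\tau}\xi),\qquad\tau\in\mathbb C.$$
For real $\tau\ge0$ we have $F\circ\Psi_\tau=g_\tau^{i\bar j}\xi_i\bar\xi_j$. For imaginary $\tau$ the maps $\Psi_\tau$ are unitary, and their closure is a compact torus $\mathbb T$. By (1.2) and (1.4), the functions $F\circ\Psi_\tau$ with $\operatorname{Re}\tau\ge0$ are locally uniformly bounded.

Let $\widehat F$ be the average of $F$ over $\mathbb T$. For each $p\in\mathbb C^{2m}$, the function $\tau\mapsto\widehat F(\Psi_\tau p)$ is subharmonic and depends only on $\operatorname{Re}\tau$, so it is convex. It is bounded on $[0,\infty)$, hence nonincreasing. Therefore $\widehat F\circ\Psi_\tau$ converges in $L^1_{loc}$ to a function $F_\infty$.

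The family $\{F\circ\Psi_\tau\}_{\tau\ge0}$ consists of nonnegative, locally uniformly bounded plurisubharmonic functions. It is thus precompact in $L^1_{loc}$. Let $G$ be a plurisubharmonic limit along a sequence $\tau_i\to\infty$. For every $\tau\in\mathbb C$, $G\circ\Psi_\tau$ is the limit of $F\circ\Psi_{\tau_i+\tau}$, so it satisfies local upper bounds independent of $\tau$.

It follows that $\tau\mapsto G(\Psi_\tau p)$ is a bounded subharmonic function on $\mathbb C$, and so it is constant. Thus $G$ is $\mathbb T$-invariant and equals its own average, which is $F_\infty$. All subsequential limits agree, so $F\circ\Psi_\tau\to F_\infty$. Since these functions are Hermitian forms in $\xi$, their coefficients converge. $\square$

**Lemma 2.2.** *The matrix $A$ is positive definite almost everywhere. For every compact $K\subset\mathbb C^m$ there is $p>1$ such that $\det g_\tau=e^{-u_\tau}$ is bounded in $L^p(K)$ for large $\tau$.*

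*Proof.* The functions $u_\tau$ are plurisubharmonic and locally uniformly bounded above. By (1.2), the balls $\{r_\tau\le1\}$ lie in a fixed compact set. Lemma 1.2 then shows that no sequence $u_{\tau_i}$ tends to $-\infty$ locally uniformly. The family is therefore precompact in $L^1_{loc}$. By Lemma 2.1 it converges to a plurisubharmonic function $u_\infty$, equal to $\log\det A$ almost everywhere. In particular $\det A>0$ almost everywhere.

By (1.4) and volume comparison, $\int_K e^{-u_\tau}=\operatorname{Vol}_{g_\tau}(K)$ is bounded for every compact $K$. Fatou's lemma gives $e^{-u_\infty}\in L^1_{loc}$. By the openness theorem [B], $e^{-p'u_\infty}$ is integrable near $K$ for some $p'>1$. For $1<p<p'$, the semicontinuity theorem [DK, Main Theorem 0.2] now gives $e^{-pu_\tau}\to e^{-pu_\infty}$ in $L^1(K)$. $\square$

*Proof of Theorem 0.2.* Take two tangent cones. By Proposition 1.1, they are given by distances $\operatorname{dist}$ and $\operatorname{dist}'$ on $\mathbb C^m$, which are locally uniform limits along sequences $\tau_i$ and $\tau_i'$. Write $g_i=g_{\tau_i}$ and $g_i'=g_{\tau_i'}$, and let $B_i(R)$ be the $g_i$-ball about $0$. Put
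$$\lambda_i=\max_{X\neq0}\frac{|X|_{g_i'}}{|X|_{g_i}} .$$
Fix $R$. By (1.2), all the balls $B_i(6R)$ lie in one compact set $K$. We claim that
$$\int_{B_i(3R)}\lambda_i^2\,dV_{g_i}\le C. \tag{2.1}$$

On each compact set, $g_i'$ is bounded below by a fixed multiple of the Euclidean metric, by (1.2) and (1.4). Its Euclidean trace is therefore at most $C\det g_i'$. So the Kähler forms of $g_i'$ have locally uniformly bounded mass. On a Euclidean ball containing $K$, they have potentials $\varphi_i$ which are bounded in $L^1$. Being plurisubharmonic, the $\varphi_i$ are then bounded in $L^q(K)$ for every $q<\infty$.

By [CC, Theorem 6.33], there are cutoff functions $\chi_i$, equal to $1$ on $B_i(3R)$ and supported in $B_i(6R)$, with $|\Delta_{g_i}\chi_i|\le C$. Since $\lambda_i^2\le\operatorname{tr}_{g_i}g_i'=\Delta_{g_i}\varphi_i$,
$$\int_{B_i(3R)}\lambda_i^2\,dV_{g_i}\le\int\varphi_i\,\Delta_{g_i}\chi_i\,dV_{g_i}\le C\int_K|\varphi_i|\det g_i .$$
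Hölder's inequality and Lemma 2.2 prove (2.1).

The inverses of $g_i$ and $g_i'$ both converge to $A$, which is positive definite almost everywhere. Hence $\lambda_i\to1$ in Lebesgue measure on $K$. By Lemma 2.2, the $g_i$-volume of $K\cap\{\lambda_i>1+\eta\}$ tends to zero for each $\eta>0$. With (2.1) and the Cauchy–Schwarz inequality, we obtain
$$\int_{B_i(3R)}(\lambda_i-1)^+\,dV_{g_i}\to0. \tag{2.2}$$

If $c$ is a minimizing $g_i$-geodesic from $x$ to $y$, then
$$\operatorname{dist}_{\tau_i'}(x,y)-\operatorname{dist}_{\tau_i}(x,y)\le\int_c(\lambda_i-1)^+ .$$
The segment inequality [CC, Theorem 2.11] therefore gives
$$\iint_{B_i(R)\times B_i(R)}(\operatorname{dist}_{\tau_i'}-\operatorname{dist}_{\tau_i})^+\,dV_{g_i}\,dV_{g_i}\le C(m)R\operatorname{Vol}B_i(R)\int_{B_i(3R)}(\lambda_i-1)^+\,dV_{g_i}.$$
The right side tends to zero by (2.2). The distances converge locally uniformly, and $g_i$-balls of fixed radius have volume bounded below. Since $R$ is arbitrary, $\operatorname{dist}'\le\operatorname{dist}$ everywhere. By symmetry the two distances are equal. $\square$

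## §3 A curvature estimate

Put $s=\log|z|^2$. Let $B:\mathbb R\to(0,1)$ be a smooth function such that $\inf B>0$ and $\sigma=-B'$ is positive and bounded. Define $f$, up to a positive factor, by
$$(\log f'')'=B,\qquad f(-\infty)=f'(-\infty)=0. \tag{3.1}$$
The functions $f$, $f'$ and $f''$ are comparable to one another.

We use the following case of a theorem of Wu–Zheng [WZ], whose function $\xi$ is our $1-B$.

*If $B=1-ce^s$ near $s=-\infty$ for some $c>0$, then $\sqrt{-1}\partial\bar\partial f(s)$ is a smooth complete Kähler metric on $\mathbb C^m$ with positive bisectional curvature.*

In the rest of this section we consider one of the two ends, $s\to+\infty$ or $s\to-\infty$, and assume that along it
$$B\to\beta\in(0,1),\qquad \sigma'/\sigma\to0. \tag{3.2}$$
Since $\sigma$ is integrable, it follows that $\sigma\to0$ along this end.

**Lemma 3.1.** *Let $\gamma=f''/f'$. Along the given end, $\gamma\to\beta$, $\gamma'=-(1+o(1))\sigma$ and $\gamma''=o(\sigma)$.*

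*Proof.* By (3.1),
$$\frac1{\gamma(s)}=\int_0^\infty e^{-\int_{s-x}^sB}\,dx,\qquad \Bigl(\frac1\gamma\Bigr)'(s)=\int_0^\infty\Bigl(\int_{s-x}^s\sigma\Bigr)e^{-\int_{s-x}^sB}\,dx .$$
By (3.2), $\sigma(s-x)/\sigma(s)\to1$ locally uniformly in $x$. For every $\eta>0$, this ratio is at most $C_\eta e^{\eta x}$ for all $x\ge0$, once $s$ is far enough along the end. Dominated convergence gives $\gamma\to\beta$ and $(1/\gamma)'=(\beta^{-2}+o(1))\sigma$.

Finally, $\gamma'=\gamma(B-\gamma)$. Hence $\gamma''=\gamma'(B-\gamma)-\gamma(\sigma+\gamma')=o(\sigma)$. $\square$

**Proposition 3.1.** *Let $\mathcal K'\subset\mathcal U_\beta$ be compact. There are $\varepsilon>0$ and $s_0>0$ with the following property. Let $h(s,y)$ be smooth on $\mathbb R\times\mathbb P^{m-1}$, and let $s_1$ lie in the given end with $|s_1|\ge s_0$. Suppose that at $s=s_1$ we have $h(s,\cdot)\in\mathcal K'$ and*
$$\|\partial_sh\|_{C^4}^2+\sum_{k=2}^4\|\partial_s^kh\|_{C^4}\le\varepsilon\sigma, \tag{3.3}$$
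*the norms being taken on $\mathbb P^{m-1}$. Then along $\{s=s_1\}$ the form*
$$\omega=\sqrt{-1}\partial\bar\partial\, f\bigl(s+h(s,[z])\bigr) \tag{3.4}$$
*is a Kähler metric with positive bisectional curvature. Moreover, $\omega$ is uniformly comparable there to $f(s)|z|^{-2}\omega_{\mathbb C^m}$, and $|\mathrm{Rm}|\le C/f(s)$.*

*Proof.* Fix a point $p$ with $s(p)=s_1$. After a unitary change of variables, use local coordinates $(y_0,y)$ centered at $p$ with $z=e^{s_1/2+y_0}(1,y)$. Put $x=y_0+\bar y_0$ and $E=\partial/\partial y_0$. Then $s-s_1=x+\log(1+|y|^2)$.

Let $\rho=s+h$, and divide $f$ by $f'(\rho(p))$. Since $h(s_1,\cdot)$ is bounded, $\sigma(\rho(p))/\sigma(s_1)\to1$ along the end. We write $\sigma$ for $\sigma(s_1)$.

The $2$-jet of the normalized metric at $p$ is a smooth function of two groups of parameters.

- The first consists of $\gamma=\gamma(\rho(p))$ and the $4$-jet of $h_0=h(s_1,\cdot)$. These range over a compact set.
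- The second consists of $\gamma'$, $\gamma''$ and the jets of $\partial_s^kh(s_1,\cdot)$, $1\le k\le4$. These are small by Lemma 3.1 and (3.3).

When the small parameters vanish, the metric is a constant multiple of that of $C(\gamma,h_0)$. This proves every assertion except the sign of the curvature.

*Step 1: the curvature of the cone.* A Kähler cone with potential $\varphi$ and transverse metric $\omega^T$ has curvature
$$R^0_{i\bar jk\bar l}=\varphi\,\bigl(R^T_{i\bar jk\bar l}-g^T_{i\bar j}g^T_{k\bar l}-g^T_{i\bar l}g^T_{k\bar j}\bigr)$$
on $E^\perp$, and every component involving $E$ or $\bar E$ vanishes. To see this, write the potential locally as $|\zeta|^2e^{\psi(y)}$, with $\psi$ in Kähler normal form. It differs from the flat potential $|\zeta|^2(1+|y|^2)$ only in terms of order at least four in $y$, and the fourth-order terms give the formula.

By (0.1) and compactness, for $\gamma$ close to $\beta$,
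$$R^0(X,\bar X,Y,\bar Y)\ge c\,|X^\perp|^2|Y^\perp|^2 , \tag{3.5}$$
where $X^\perp$ is the part of $X$ orthogonal to $E$. For each metric, use the unitary frame obtained by Gram–Schmidt from the coordinate frame. Its first vector is $e=E/|E|$. In these frames,
$$R=R^0+O(\sqrt{\varepsilon\sigma}+\sigma). \tag{3.6}$$

*Step 2: the radial curvatures.* We claim the more precise estimate
$$R(E,\bar E,Y,\bar Y)=\bigl(1+O(\varepsilon)+o(1)\bigr)\,\sigma\,|Y|^2 . \tag{3.7}$$
The matrix $G$ of the metric depends on $y_0$ only through $x$. Hence
$$R(E,\bar E,\cdot,\cdot)=-G_{xx}+G_xG^{-1}G_x . \tag{3.8}$$
Expand this to first order in the small parameters. The parameters $\gamma''$ and $\partial_s^kh$ with $k\ge2$, together with all quadratic terms, contribute $O(\varepsilon\sigma)+o(\sigma)$. It remains to find the terms linear in $\gamma'$ and in $\partial_sh$.

For the first, take $h$ independent of $s$. The coframe $(\partial\rho,dy)$ then has coefficients independent of $x$. In this coframe $G=\operatorname{diag}(f'',f'G_0)$, where $G_0$ depends only on $y$. So (3.8) has, relative to $G$, the eigenvalues
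$$-(\log f'')''=-\gamma'-(\gamma'/\gamma)'\qquad\text{and}\qquad-(\log f')''=-\gamma' .$$
The term linear in $\gamma'$ is therefore $-\gamma'G$.

For the second, take $\gamma$ constant and $h=h_0+\eta\,(s-s_1)k(y)$, with $\eta$ small. Up to $O(\eta^2)$, the potential is $e^{\gamma x}$ times a function affine in $x$. The same is true of its complex Hessian, so
$$G=e^{\gamma x}P,\qquad P=P_0(y)+\eta\bigl(P_1(y)+xP_2(y)\bigr)+O(\eta^2).$$
Then (3.8) equals $e^{\gamma x}(-P_{xx}+P_xP^{-1}P_x)=O(\eta^2)$. Thus there is no term linear in $\partial_sh$. With Lemma 3.1, this proves (3.7).

*Step 3: positivity.* Let $X=ae+X^\perp$ and $Y=be+Y^\perp$ be unit vectors, and put $q=|X^\perp||Y^\perp|$. Set
$$\Xi=X\otimes\bar X-|a|^2e\otimes\bar e,\qquad \Upsilon=Y\otimes\bar Y-|b|^2e\otimes\bar e .$$
Then $|\Xi|\le3|X^\perp|$, $|\Upsilon|\le3|Y^\perp|$, and
$$R(X,\bar X,Y,\bar Y)=|a|^2R(e,\bar e,Y,\bar Y)+|b|^2R(X,\bar X,e,\bar e)-|a|^2|b|^2R(e,\bar e,e,\bar e)+R(\Xi,\Upsilon).$$

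Let $\kappa=\sigma/|E|^2$, which is comparable to $\sigma$. We have $|a|^2+|b|^2-|a|^2|b|^2=1-q^2$. So by (3.7), for $\varepsilon$ small and $s_0$ large, the first three terms sum to at least $\kappa(\tfrac12-q^2)$. By (3.5) and (3.6),
$$R(\Xi,\Upsilon)\ge cq^2-C(\sqrt{\varepsilon\sigma}+\sigma)\,q\ \ge\ \tfrac c2q^2-C'(\varepsilon\sigma+\sigma^2).$$
Once $\kappa\le c/2$, we get
$$R(X,\bar X,Y,\bar Y)\ge\tfrac12\kappa-C'(\varepsilon\sigma+\sigma^2).$$
This is positive if $\varepsilon$ is small and $s_0$ is large. $\square$

## §4 Nonuniqueness and the sharpness of the criterion

We first choose the radial profile. Let $\ell_k$ be any sequence with $\ell_1\ge1$ and $\ell_{k+1}\ge2\ell_k$. For $s\ge0$ put
$$b(s)=\sum_k\frac{s}{s+\ell_k},\qquad \delta=b'=\sum_k\frac{\ell_k}{(s+\ell_k)^2},\qquad \sigma=-b''=\sum_k\frac{2\ell_k}{(s+\ell_k)^3}.$$

**Lemma 4.1.** *As $s\to\infty$, $b\to\infty$ and $\delta\to0$. For $s>0$,*
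$$b(s)\le\#\{k:\ell_k\le s\}+2,\qquad \delta^2\le36\sigma,\qquad |\sigma'|\le\frac{3\sigma}{s},\qquad|\sigma''|\le\frac{12\sigma}{s^2}.$$

*Proof.* All the assertions except $\delta^2\le36\sigma$ follow by estimating the series term by term. Write $\delta=\delta_1+\delta_2$, where $\delta_1$ contains the terms with $\ell_k\le s$. Then $\delta_1\le s\sigma$ and $\delta_1\le2/s$, so $\delta_1^2\le2\sigma$. If $\ell$ is the least $\ell_k$ exceeding $s$, then $\delta_2\le2/\ell$ and $\sigma\ge1/(4\ell^2)$, so $\delta_2^2\le16\sigma$. $\square$

*Proof of Theorem 0.1.* Choose $B$ as in §3, with $B=1-e^s$ near $-\infty$ and $B=\beta+\delta$ near $+\infty$. Then (3.2) holds as $s\to+\infty$.

Since $\mathcal K$ is compact and connected, it contains finite chains of arbitrarily small mesh that come arbitrarily close to each of its points. Concatenating such chains gives a sequence in $\mathcal K$ whose consecutive differences tend to $0$ and whose set of limit points is $\mathcal K$. If the meshes are small, the segments joining consecutive terms lie in $\mathcal U_\beta$. Precede this sequence by the vertices of a polygonal path in $\mathcal U_\beta$ from $0$ to its first term. Call the resulting sequence $h_0=0,h_1,h_2,\dots$.

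Fix a smooth function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Define
$$h_a=h_k+\chi(a-k)(h_{k+1}-h_k),\qquad k\le a\le k+1.$$
The closure $\mathcal K'$ of this path is a compact subset of $\mathcal U_\beta$. Each $a$-derivative of $h_a$ is bounded in every $C^l$ norm. The limit points of $h_a$ as $a\to\infty$ are exactly the elements of $\mathcal K$.

Take $\varepsilon$ and $s_0$ from Proposition 3.1. Increase $s_0$ so that $s_0\ge1$ and $B=\beta+\delta$ on $[s_0,\infty)$. For small $\eta>0$, put
$$h(s,\cdot)=0\quad(s\le s_0),\qquad h(s,\cdot)=h_{\eta(b(s)-b(s_0))}\quad(s\ge s_0).$$
By Lemma 4.1 and the chain rule,
$$\|\partial_sh\|_{C^4}\le C\eta\delta\le 6C\eta\sqrt\sigma,\qquad \|\partial_s^kh\|_{C^4}\le C\eta\sigma\quad(2\le k\le4).$$
So (3.3) holds for small $\eta$. The form (3.4) is therefore a smooth Kähler metric $g$ on $\mathbb C^m$ with positive bisectional curvature. This follows from [WZ] for $s\le s_0$, and from Proposition 3.1 for $s\ge s_0$.

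For $s\ge0$, the metric is comparable to $f(s)(ds^2+g_{S^{2m-1}})$. Also $f'/f$ lies between two positive constants. Hence $g$ is complete, and $r^2$ is comparable to $f(s)$ for large $s$. It follows that $g$ has maximal volume growth and that $|\mathrm{Rm}|\le C(1+r)^{-2}$.

Given $R_i\to\infty$, define $s_i$ by $f(s_i)=R_i^2$. Along a subsequence, $h(s_i,\cdot)\to h_\infty\in\mathcal K$. Every element of $\mathcal K$ arises in this way for some choice of $R_i$. Since $B\to\beta$ and the $s$-derivatives of $h$ tend to zero, the pullbacks of $R_i^{-2}g$ under $z\mapsto e^{s_i/2}z$ converge locally uniformly on $\mathbb C^m\setminus\{0\}$ to the metric of $C(\beta,h_\infty)$. The region $\{s\le s_i-L\}$ has diameter at most $Ce^{-\beta L/2}R_i$ for large $i$. The convergence therefore holds in the pointed Gromov–Hausdorff sense. This identifies all the tangent cones.

It remains to find a $\mathcal K$ giving non-isometric cones. Let $h_*\neq0$ be supported in a small ball of $\mathbb P^{m-1}$, and so small that
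$$\mathcal K=\{ah_*:0\le a\le1\}\subset\mathcal U_\beta. \tag{4.1}$$
The vertex is the only singular point of $C(\beta,ah_*)$. So the maximum $\mu(a)$ of the scalar curvature on the unit sphere about the vertex is an isometry invariant. By Step 1 of Proposition 3.1,
$$\mu(a)=\max\mathcal R^T-m(m-1).$$

The mean of $\mathcal R^T$ does not depend on $a$, and $\mathcal R^T$ is constant for $a=0$. It is not constant for $a=1$. Indeed, a Kähler metric of constant scalar curvature is real analytic, while our $\omega^T$ agrees with $\beta\omega_{FS}$ on an open set without being equal to it. Thus $\mu(1)>\mu(0)$. Since $\mu$ is continuous, it takes a continuum of values. $\square$

*Proof of Theorem 0.3.* For the metric just constructed and for large $s$,
$$u=-\log\det g=ms-m\log f(s)+O(1),\qquad \log r^2=\log f(s)+O(1)=\beta s+b(s)+O(1).$$
Put $\nu_0=m(\beta^{-1}-1)$ and $L=\log(2+r^2)$. Since $b$ is nonnegative, increasing and Lipschitz,
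$$\nu_0L-\frac m\beta\,b(L/\beta)-C\le u\le\nu_0L+C\qquad\text{on }\mathbb C^m .$$
In particular, $dz_1\wedge\dots\wedge dz_m$ has polynomial growth. As in Lemma 1.1, the heat flow $v(t)$ of $u$ at the origin satisfies $v'=w$.

The Gaussian upper bound and maximal volume growth give
$$\int H(o,y,t)\,|L(y)-\log t|\,dV(y)\le C\qquad(t\ge1).$$
Hence
$$\nu_0\log t-\frac m\beta\,b(\beta^{-1}\log t)-C\le v(t)\le\nu_0\log t+C .$$
Since $b(s)=o(s)$ and $tv'(t)$ is monotone, $\nu=\nu_0$. By Lemma 4.1,
$$D(t)=\nu\log t-v(t)+v(1)\le\frac m\beta\,\#\{k:\ell_k\le\beta^{-1}\log t\}+C .$$
Now choose the $\ell_k$ at the outset so large that $\Theta(e^{\beta\ell_k})\ge2mk/\beta$. Then $D(t)\le\tfrac12\Theta(t)+C$, which is at most $\Theta(t)$ for large $t$. $\square$

**Remark.** The function $b$ plays two roles in these examples. It is the parameter along the path of cones, and it controls the defect $D$. The vanishing of the term linear in $\partial_sh$ in (3.7) is what allows the cone to move at a speed comparable to $b'$, and so to match the threshold in Theorem 0.2.

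## §5 Applications

Suppose that $M$ has bounded nonnegative bisectional curvature and maximal volume growth. By [N2], the Kähler–Ricci flow $g(t)$ exists for all time, has nonnegative bisectional curvature, and satisfies $|\mathrm{Rm}|\le C/t$. Its blow-down limits along sequences of times are used in the work of Chau–Tam [CT]. Passing to a subsequence cannot be avoided.

**Corollary 5.1.** *There is a complete Kähler metric on $\mathbb C^m$, with bounded positive bisectional curvature and maximal volume growth, for which $(\mathbb C^m,t^{-1}g(t),0)$ has a continuum of non-isometric pointed Gromov–Hausdorff limits as $t\to\infty$.*

*Proof.* Take the metric of Theorem 0.1 for the set (4.1). The distance distortion estimate [H, §17] gives
$$\operatorname{dist}_{g(0)}-C\sqrt t\le\operatorname{dist}_{g(t)}\le\operatorname{dist}_{g(0)}. \tag{5.1}$$
Given $h\in\mathcal K$, choose $t_i\to\infty$ so that $t_i^{-1}g(0)$ converges to $C(\beta,h)$. Let $N$ be a subsequential limit of $t_i^{-1}g(t_i)$. By (5.1), there is a correspondence between $N$ and $C(\beta,h)$ of bounded distortion. So the tangent cone of $N$ at infinity is $C(\beta,h)$. Non-isometric cones therefore give non-isometric limits. $\square$

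Tangent cones at a point are unique in Alexandrov spaces, and in the polarized Kähler–Einstein limits of [DS]. This fails for limits with a lower bound on the bisectional curvature.

**Corollary 5.2.** *There is a noncollapsed pointed Gromov–Hausdorff limit of complete Kähler metrics on $\mathbb C^m$ with positive bisectional curvature which has a continuum of non-isometric tangent cones at one point.*

*Proof.* We use the end $s\to-\infty$. Take $B>\beta/2$ as in §3, with $B(s)=\beta-\delta(-s)$ near $-\infty$. Let $\psi:\mathbb R\to[0,1]$ be smooth, onto, $1$-periodic and zero near the integers. With $h_*$ as in (4.1), put $h=0$ for $s\ge-s_0$, and
$$h(s,\cdot)=\psi\bigl(\eta(b(-s)-b(s_0))\bigr)\,h_*\qquad(s\le-s_0).$$
For $s_0$ large and $\eta$ small, (3.4) is a Kähler metric on $\mathbb C^m\setminus\{0\}$. By Proposition 3.1 it has positive bisectional curvature on $\{s\le-s_0\}$. Its completion $X$ adds one point. As in §4, the tangent cones at that point are the cones $C(\beta,ah_*)$, $0\le a\le1$.

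Choose $s_k\to\infty$ so that $h$ vanishes near $s=-s_k$. Let $h^{(k)}$ equal $h$ for $s\ge-s_k$ and $0$ otherwise. For $S_k>s_k$, choose $B_k$ as in §3, equal to $B$ on $[-S_k,\infty)$ and of the form $1-ce^s$ near $-\infty$. Normalize the corresponding function $f_k$ so that $f_k''=f''$ on $[-S_k,\infty)$. As $S_k\to\infty$, $f_k\to f$ smoothly on compact intervals.

For $S_k$ large enough, the form $\omega_k=\sqrt{-1}\partial\bar\partial f_k(s+h^{(k)})$ is therefore a Kähler metric with positive bisectional curvature on the compact set $\{-s_k\le s\le-s_0\}$. Elsewhere it is a Wu–Zheng metric. So $\omega_k$ is smooth and complete on $\mathbb C^m$, with positive bisectional curvature.

These metrics converge smoothly to the metric of $X$ away from the origin. The $\omega_k$-diameter of $\{s\le-L\}$ is at most $C\sqrt{f(-L)}$ for large $k$. They therefore converge to $X$ in the pointed Gromov–Hausdorff sense, without collapsing. $\square$
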